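# The quartic gap between the quenched and averaged rate functions of planar random walks in random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random walk in a random environment can travel at an atypical velocity against a typical environment, or with the help of an atypical one. The two costs are given by the quenched and the averaged rate function. For non-nestling walks in dimension four or more, they coincide near the typical velocity. Yilmaz and Zeitouni exhibited a perturbative family of planar walks for which they do not. We compute the difference, to leading order, for every non-nestling walk in a uniformly elliptic i.i.d. environment on $\mathbb Z^2$. It equals $\pi/24$ times the square of a quadratic form that measures the fluctuations of the quenched mean. The disorder is not assumed to be small. The constant comes from the free energy of the continuum directed polymer.

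## 1. Introduction

### 1.1. The model

Let $\omega=(\omega_x)_{x\in\mathbb Z^2}$ be i.i.d. probability vectors on $\{\pm e_1,\pm e_2\}$, with joint law $\mathbb P$. Given $\omega$, let $X$ be the Markov chain that starts at $x$ and steps from $y$ to $y+e$ with probability $\omega_y(e)$. Its law $P_x^\omega$ is the *quenched* law, and $P_x=\mathbb E P_x^\omega$ is the *averaged* law. The local drift is $d(x)=\sum_e\omega_x(e)e$.

We assume throughout that there are $\kappa,\delta_0>0$ and $\ell\in\mathbb R^2$ such that, almost surely,
$$\omega_0(e)\ge\kappa\ \text{ for all } e,\qquad d(0)\cdot\ell\ge\delta_0. \tag{1.1}$$
That is, the walk is *uniformly elliptic* and *non-nestling*. It then has a deterministic velocity $v\neq0$ [19].

### 1.2. The rate functions: equality and inequality

We start from the following known result.

**Theorem 1.1** ([17, 21, 22]). *The sequence $X_n/n$ satisfies a large deviation principle under $P_0$, and under $P_0^\omega$ for almost every $\omega$. The rate functions $I_a\le I_q$ are deterministic and convex. They are the Legendre transforms of*
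$$\Lambda_a(\theta)=\lim_n\frac1n\log E_0\,e^{\theta\cdot X_n},\qquad \Lambda_q(\theta)=\lim_n\frac1n\log E_0^\omega e^{\theta\cdot X_n}.$$
*The function $\Lambda_a$ is analytic near $0$. Its gradient at $0$ is $v$, and its Hessian $\Sigma$ at $0$ is positive definite.*

Much less is known about $I_q$. In dimension at least four, Yilmaz [23] proved that $I_q=I_a$ near $v$. Yilmaz and Zeitouni [24] showed that this can fail in dimensions two and three. In their examples the steps along one axis have deterministic probabilities, and the other steps are weakly and symmetrically disordered. They proved that $I_q$ and $I_a$ then do not coincide on any neighborhood of $v$, and they left general environments open. The recent preprint [25] compares the two functions near the origin, rather than near $v$.

More is known for *space-time* environments, which are resampled at each step. In dimension $1+1$ the rate functions agree only at the velocity [24], and Barraquand and Corwin [4] computed $I_q$ for Beta environments. Das, Drillick and Parekh [9] proved that deviations of order $n^{3/4}$ are governed by the stochastic heat equation, as predicted in [15]; see also [11].

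Our aim is to determine $I_q-I_a$ near $v$ for a general static environment.

### 1.3. The continuum model

Let $W$ be space-time white noise and let $\beta\ge0$. Let $Z(s,x;t,y)$ be the fundamental solution of $\partial_tZ=\frac12\partial_y^2Z+\beta ZW$. It satisfies the Chapman–Kolmogorov equation and is independent over disjoint time intervals. Moreover $Z(0,x;t,y)$ has the law of $e^{-(x-y)^2/2t}Z(0,0;t,0)$; see [1].

For a probability measure $\mu$ on $\mathbb R$, set
$$\mathcal Z_T(\mu)=\int\mu(dx)\int Z(0,x;T,y)\,dy .$$
Let $B,B'$ be independent Brownian motions with initial law $\mu$, and let $\mathcal L_t=\int_0^t\delta(B_s-B'_s)\,ds$. The chaos expansion gives
$$E\,\mathcal Z_T(\mu)^2=Ee^{\beta^2\mathcal L_T},\qquad E\Big[\mathcal Z_T(\mu)\prod_{i=1}^kW(\varphi_i)\Big]=\beta^kE\prod_{i=1}^k\int\varphi_i(t,B_t)\,dt, \tag{1.2}$$
whenever the test functions $\varphi_i$ have disjoint time supports in $(0,T)$.

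**Theorem 1.2** ([2, 8, 10]). *For every $s>0$,*
$$\lim_{t\to\infty}\frac1tE\log Z(0,0;t,0)=-\frac{\beta^4}{24},\qquad \lim_{t\to\infty}\frac1t\log E\,Z(0,0;t,0)^s=\frac{\beta^4(s^3-s)}{24}.$$

The first limit combines the convergence in probability from [2] with the lower tail bound of [8]. The second is Theorem 1.1(a) of [10]. General $\beta$ follows from $\beta=1$ by scaling.

### 1.4. The main result

**Theorem 1.3.** *Assume (1.1). For every $u\in\mathbb R^2$ the limit*
$$Q(u)=\lim_{n\to\infty}n^{-1/2}\operatorname{Var}_{\mathbb P}\big(E_0^\omega[u\cdot X_n]\big)$$
*exists. It is a quadratic form, and $Q(u)=0$ if and only if $u\cdot d(0)$ is almost surely constant. As $\theta\to0$,*
$$\Lambda_a(\theta)-\Lambda_q(\theta)=\frac\pi{24}\,Q(\theta)^2+o(|\theta|^4), \tag{1.3}$$
*and, as $\xi\to v$,*
$$I_q(\xi)-I_a(\xi)=\frac\pi{24}\,Q\big(\Sigma^{-1}(\xi-v)\big)^2+o(|\xi-v|^4). \tag{1.4}$$

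Thus $I_q$ has a Taylor expansion of order four at $v$, which agrees with that of $I_a$ up to order three. The conclusion of [24] holds for every planar walk satisfying (1.1) whose local drift is random. If the law of $d(0)$ is not carried by a line, then $I_q>I_a$ on a punctured neighborhood of $v$.

The constant can be guessed as follows. The variable $E_0^\omega e^{\theta\cdot X_n-n\Lambda_a(\theta)}$ is a polymer partition function that equals one at $\theta=0$. So $|\theta|$ acts as a weak coupling, however strong the disorder is. To first order the variance of this partition function is $Q(\theta)\sqrt n$, while that of $\mathcal Z_n(\delta_0)$ is $\beta^2\sqrt{n/\pi}$. Matching the two gives $\beta^4/24=\pi Q(\theta)^2/24$.

**Remark 1.4.** The space-time walk with uniformly distributed jump probabilities is not covered by (1.1), but it provides a check. There $I_q(\xi)=1-\sqrt{1-\xi^2}$ by [4], and $I_a$ is the rate function of simple random walk. The gap is $\xi^4/24+O(\xi^6)$. This agrees with (1.4), since $\Sigma=1$ and $Q(u)=u^2/\sqrt\pi$ for that model.

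**Remark 1.5.** We do not treat nestling walks or dimension three. In directions where $Q$ vanishes, we do not determine the true order of the gap.

### 1.5. Outline of the paper

The natural time scale is $N=|\theta|^{-4}$. A scaling limit at this scale does not by itself give (1.3), because in $\Lambda_q$ time goes to infinity first. Bolthausen and den Hollander [6] carried a free energy through a weak coupling limit by coarse graining on the scale of the continuum model. Caravenna and Giacomin [7] extended that method to general renewal processes. For lattice directed polymers, the analogue of (1.3) is due to Nakashima [16].

Section 2 develops the regeneration structure of one and two walks. The proof, in Section 3, has four steps.

1. *From the environment to white noise.* The disorder is not small and the walk revisits sites, so we have no convenient chaos expansion. We build a white noise from the quenched mean at a large fixed time. We then show that it accounts for almost all the variance of the partition function.
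2. *The lower bound.* Superadditivity reduces this bound to a lower tail estimate at scale $N$. We prove the estimate by restarting at stopping times, a device used for polymers by Junk [13].
3. *Coarse graining and the upper bound.* We use fractional moments, as in [14, 20, 24]. To retain the sharp constant, we average the environment in a thin part of each block, which smooths out the starting point.
4. *Back to the rate functions.*

Three auxiliary results are proved in the appendices.

## 2. A closer look at the regeneration structure

By a lattice symmetry we may assume $v_1>0$. We fix $u\in\mathbb R^2$ and let $N\to\infty$ along a sequence of integers, with
$$\theta=\theta_N,\qquad N^{1/4}\theta_N\to u. \tag{2.1}$$
Statements involving $N$ are meant for large $N$. The constants $c,C>0$ do not depend on $N$.

### 2.1. Bridges and the partition function

The *level* of a site $x$ is $x_1$. A *cut* of a path is a level, not below the initial one, that the path reaches and afterwards never goes below. The site where a cut is first reached is a *cut point*.

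A *bridge* is a finite path that never goes below its initial level and ends on first reaching some level. It *spans* the levels from the initial one (included) to the final one (excluded). A *piece* is a nontrivial bridge with no cuts except its initial and final levels. Every bridge is a concatenation of pieces in a unique way.

For a finite path $\gamma$, write $|\gamma|$ for its number of steps and $\Delta(\gamma)$ for its displacement. Write $\omega(\gamma)$ for its quenched probability, and put $p(\gamma)=\mathbb E\,\omega(\gamma)$. Let $\mathbb E^\gamma$ denote expectation under $\omega(\gamma)\,d\mathbb P/p(\gamma)$. This is a product measure that differs from $\mathbb P$ only at the sites from which $\gamma$ steps. It therefore makes sense for transient infinite paths too.

Theorem 1.1 and Chernoff's bound give
$$P_0\big(X_k\cdot e_1\le v_1k/2\text{ for some }k\ge n\big)\le Ce^{-cn}. \tag{2.2}$$
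Let $\mathcal D$ be the event that the walk never goes below its initial level. By [19], $q=P_0(\mathcal D)>0$. Under $P_0$ the walk consists of an *initial segment*, which ends at the first cut point, followed by independent pieces $\gamma_1,\gamma_2,\dots$ with law $p$.

Put $A_x=P_x^\omega(\mathcal D)/q$ and $h(y)=\mathbb E[A_0A_{ye_2}]$. By (2.2), $A_x$ is within $Ce^{-cr}$ in $L^1$ of a function, bounded by $1/q$, of the environment within distance $r$ of $x$. Also $A_{ye_2}\ge\kappa^{|y|}A_0$. Hence
$$|h(y)-1|\le Ce^{-c|y|},\qquad \inf_yh(y)>0. \tag{2.3}$$

**Lemma 2.1.** *Let two walks evolve independently in the same environment, starting at levels at most $k$. Under the averaged law, their first common cut $J\ge k$ satisfies $P(J>k+r)\le Ce^{-cr}$.*

*Proof.* Stop both walks when they first reach level $k$. The environment at levels $\ge k$ is then unexplored, so $k$ is a common cut with conditional probability at least $q^2\inf h$.

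If it is not, let $k'$ be the first level such that one of the walks goes below $k$ between reaching $k$ and reaching $k'$. By (2.2), the conditional probability of $k+r<k'<\infty$ is at most $Ce^{-cr}$. So for small $c$ the conditional mean of $e^{c(k'-k)}\mathbf 1_{k'<\infty}$ is bounded by a constant smaller than one. The value of $k'$ is determined by the walks stopped at level $k'$, so we can iterate from there. ∎

By (2.2), a walk started at level $k$ reaches $J$ in a time with exponential tails. In particular, the lengths of the pieces and of the initial segment have exponential tails.

Set
$$w(\gamma)=e^{\theta\cdot\Delta(\gamma)-\Lambda_a(\theta)|\gamma|},\qquad S(\gamma)=u\cdot(\Delta(\gamma)-v|\gamma|).$$
For small $\theta$ and $a$, decomposing at cut points shows that $\sum_ne^{-an}E_0e^{\theta\cdot X_n}$ is finite exactly when $\sum_{\text{pieces}}p(\gamma)e^{\theta\cdot\Delta(\gamma)-a|\gamma|}<1$. Therefore, as in [22],
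$$\sum_{\text{pieces}}p(\gamma)w(\gamma)=1. \tag{2.4}$$
Let $\bar P_\theta$ be the law of a concatenation of i.i.d. pieces with law $pw$, and let $\bar P=\bar P_0$. Differentiating (2.4) gives $\bar E S(\gamma_1)=0$. With $\Delta=\Delta(\gamma_1)$, define
$$\lambda=\frac1{\bar E\Delta_1},\qquad \alpha_\theta=\frac{\bar E_\theta\Delta_2}{\bar E_\theta\Delta_1},\qquad \sigma^2=\lambda\,\bar E(\Delta_2-\alpha_0\Delta_1)^2,\qquad \hat x=\Big(\frac{x_1}N,\frac{x_2-\alpha_\theta x_1}{\sigma\sqrt N}\Big).$$
In the coordinates $\hat x$, a path with law $\bar P_\theta$ converges to the graph of a standard Brownian motion.

For a probability measure $\mu$ on level $0$, our partition functions are
$$G(x,y)=\sum_{\text{bridges }\gamma:\,x\to y}\omega(\gamma)w(\gamma),\qquad G_n(\mu)=\sum_x\mu(x)\sum_{y:\,y_1=n}G(x,y).$$
Here $G(x,x)=1$, and we write $G_n$ for $G_n(\delta_0)$. The mean $g(x,y)=\mathbb EG(x,y)$ is the $\bar P_\theta$-probability that $y-x$ is a cut point. We have
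$$c\le\mathbb EG_n(\mu)\le1\qquad\text{for all }n. \tag{2.5}$$
Indeed, for a large constant $r$ there is a cut in $[n-r,n]$ with probability at least $1/2$. It can be followed by one-step pieces up to level $n$.

**Lemma 2.2.** *With $k=y_1-x_1\ge0$,*
$$g(x,y)\le C(1+k)^{-1/2}\exp\big(Ck/N-|\hat y_2-\hat x_2|\big). \tag{2.6}$$

*Proof.* The variable $\hat\Delta_2$ is centered under $\bar P_\theta$. So for $|\varepsilon|\le1$ there is $\chi\in[0,C/N]$ such that
$$p(\gamma)w(\gamma)\exp\big(\varepsilon\hat\Delta_2(\gamma)-\chi\Delta_1(\gamma)\big) \tag{2.7}$$
is a probability law on pieces. Taking $\varepsilon=\pm1$, it suffices to show that under (2.7) a given site of level $k$ is a cut point with probability at most $C(1+k)^{-1/2}$.

Consider the two-step pieces $(e_2,e_1)$ and $(-e_2,e_1)$. Except with probability $Ce^{-ck}$, at least $ck$ pieces of these two kinds occur below level $k$. Condition on everything except their kinds. If $k$ is a cut, the position at level $k$ is then a constant plus twice a binomial variable. The bound follows. ∎

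### 2.2. Two walks in the same environment

The use of common cuts goes back to [5, 18]. Let $\mathbf P_y$ be the averaged law of two walks from $0$ and $ye_2$ in the same environment, conditioned on $\mathcal D$ for both. Let $0=J_0<J_1<\cdots$ be their common cuts. Let $Y_ke_2$ be the second walk's cut point at $J_k$ minus the first walk's.

The pair $(\gamma,\gamma')$ of bridges below $J_1$ has probability
$$\mathbf P_y(\gamma,\gamma')=\mathbb E[\omega(\gamma)\omega(\gamma')]\,\frac{h(Y_1)}{h(y)}. \tag{2.8}$$
Given this pair, the rest of the two paths has law $\mathbf P_{Y_1}$, up to translation. Both facts follow from the independence of the environments below and above a given level.

Let $\mathbf P_\infty$ be the law of two independent $\bar P$-paths. Under it, $(\gamma,\gamma')$ has probability $p(\gamma)p(\gamma')$. Paths with $|\gamma|+|\gamma'|<|y|/2$ cannot meet, so (2.3) and Lemma 2.1 give
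$$\sum_{\gamma,\gamma'}\big|\mathbf P_y(\gamma,\gamma')-\mathbf P_\infty(\gamma,\gamma')\big|\,e^{c(|\gamma|+|\gamma'|)}\le Ce^{-c|y|}. \tag{2.9}$$
We call a function on $\mathbb Z$ *localized* if it is $O(e^{-c|y|})$ for some $c>0$.

**Lemma 2.3.** *For small complex $\theta$ there is a function $f_\theta$ on $\mathbb Z$, analytic in $\theta$, such that $f_0=1$, the function $f_\theta-1$ is localized uniformly in $\theta$, and*
$$\mathbf E_y[w(\gamma)f_\theta(Y_1)]=f_\theta(y).$$

*Proof.* Under $\mathbf P_y$, the first walk has the bounded density $D_y=\mathbb E^X[A_{ye_2}]/h(y)$ with respect to $\bar P$. Approximate $A_{ye_2}$ at radius $j-1$. This shows that $D_y$ is within $Ce^{-cj}$ in $L^2(\bar P)$ of a function of the first $j$ pieces. Now approximate it at radius $c|y|$, with $c$ small. By (2.2) the walk visits that ball with probability at most $Ce^{-c|y|}$, so $D_y$ is within $Ce^{-c|y|}$ of a constant.

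The products $w_j=w(\gamma_1)\cdots w(\gamma_j)$ form a $\bar P$-martingale, with $\|w_j\|_2\le e^{C|\theta|j}$. Hence, for small $\theta$,
$$|\mathbf E_y[w_{j+1}-w_j]|\le Ce^{-c(j+|y|)}.$$
Put $f_\theta(y)=\lim_j\mathbf E_yw_j$. If $\gamma$ consists of $K$ pieces, then
$$\mathbf E_yw_j=\mathbf E_y\big[w(\gamma)\,\mathbf E_{Y_1}[w_{j-K}];K\le j\big]+\mathbf E_y[w_j;K>j].$$
Let $j\to\infty$. The first term converges by dominated convergence, and the second vanishes by Cauchy–Schwarz. ∎

By the lemma and the symmetry between the walks, the variables
$$\tilde w=w(\gamma)\frac{f_\theta(Y_1)}{f_\theta(Y_0)},\qquad \tilde w'=w(\gamma')\frac{f_\theta(-Y_1)}{f_\theta(-Y_0)}$$
have mean one under each $\mathbf P_y$. Let $\eta=u\cdot\nabla_\theta f_\theta|_{\theta=0}$, which is localized. Differentiating at $\theta=0$, we see that
$$\zeta=S(\gamma)+\eta(Y_1)-\eta(Y_0),\qquad \zeta'=S(\gamma')+\eta(-Y_1)-\eta(-Y_0) \tag{2.10}$$
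are centered.

Define $V_\theta$ by $e^{V_\theta(y)}=\mathbf E_y[\tilde w\tilde w']$. For real $\theta$ we have $\mathbf E_\infty[w(\gamma)w(\gamma')]=1$, because two independent $\bar P_\theta$-paths have a positive common cut almost surely. This identity extends to complex $\theta$. By (2.9), $V_\theta$ is therefore localized, uniformly in small complex $\theta$. Since $e^{V_\theta(y)}-1=\mathbf E_y[(\tilde w-1)(\tilde w'-1)]$, Cauchy's estimates give, in the regime (2.1),
$$V_\theta(y)=N^{-1/2}\big(b(y)+o(1)e^{-c|y|}\big),\qquad b(y):=\mathbf E_y[\zeta\zeta']. \tag{2.11}$$
The function $b$ is localized, and it is quadratic in $u$.

For real $\theta$, let $\mathbf P_y^\theta$ be the Markov chain of pairs obtained by multiplying (2.8) by $\tilde w\tilde w'e^{-V_\theta(y)}$. It satisfies (2.9) uniformly in small $\theta$, with $\mathbf P_\infty$ replaced by the law of two independent $\bar P_\theta$-paths.

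**Lemma 2.4.** *For every localized $\phi$, uniformly in small $\theta$,*
$$\sup_{y,n}\ \mathbf E_y^\theta\exp\Big(n^{-1/2}\sum_{k<n}|\phi(Y_k)|\Big)<\infty. \tag{2.12}$$
*There is also a measure $\nu$ on $\mathbb Z$, integrating all localized functions, with the following property. Suppose that $\theta_N\to0$ and that $Y_0/(\sigma\sqrt N)$ converges in law to $B'_0-B_0$. Put $k(t)=\min\{k:J_k\ge tN\}$. Then, in law and locally uniformly in $t$,*
$$\Big(\frac{|Y_{k(t)}|}{\sigma\sqrt N},\ \frac1{\sqrt N}\sum_{k<k(t)}\phi(Y_k)\Big)\longrightarrow\big(|B_t-B'_t|,\ \nu(\phi)\mathcal L_t\big).$$

The proof is in Appendix A. From now on the coupling constant of the continuum model is given by
$$\beta^2:=\nu(b). \tag{2.13}$$
Proposition 2.6 below shows that this number is nonnegative.

### 2.3. Local functions and the quenched mean

A *local function* is a bounded measurable function of finitely many $\omega_x$. Let $\tau_x$ denote the shifts of the environment. The form
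$$\langle F,F'\rangle=\sum_x\operatorname{Cov}(F,F'\circ\tau_x)$$
is positive semidefinite on local functions.

Let $F$ be a centered local function of the sites within distance $r$ of $0$. Put $F_x=\mathbb E^X[F\circ\tau_x]$. This is bounded, and it vanishes unless $X$ comes within distance $r$ of $x$. Let $\Xi_j$ be the sum of $F_x$ over the sites whose level is spanned by $\gamma_j$. For $j>r$, it is a fixed function of $\gamma_{j-r},\dots,\gamma_{j+r}$, bounded by a constant times their total length. Define
$$m(F)=\sum_{|i-j|\le r}\bar E[S(\gamma_i)\,\Xi_j],\qquad j>r.$$

**Lemma 2.5.** *For $j>r$ and $i>2r$,*
$$\bar E_\theta\,\Xi_j=N^{-1/4}\big(m(F)+o(1)\big),\qquad \sum_xE_0[S(\gamma_i)\,F\circ\tau_x]=m(F). \tag{2.14}$$

*Proof.* Let $l_j$ be the final level of $\gamma_j$. The numbers $\bar EF_x=\mathbb E[A_0\,F\circ\tau_x]$ decay exponentially in $|x|$. So the series $s_j=\sum_x\bar E[F_x;x_1\ge l_j]$ converges absolutely. Restarting after $\gamma_1$ gives $s_{j+1}=s_j$ for $j\ge r$. Hence $\bar E\,\Xi_j=s_{j-1}-s_j=0$ for $j>r$. The first formula follows on expanding $\prod_{|i-j|\le r}w(\gamma_i)$ to first order in $\theta$.

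In the second formula we may replace $F\circ\tau_x$ by $F_x$. The terms with $x_1<l_{i-r-1}$ are determined before $\gamma_i$. For the terms with $x_1\ge l_{i+r}$, the conditional means given the path up to $\gamma_i$ add up to the constant $s_r$. Both groups contribute zero, as $S(\gamma_i)$ is centered. What remains is $\sum_{|j-i|\le r}\bar E[S(\gamma_i)\Xi_j]=m(F)$. ∎

We apply this to the centered quenched mean $H_n=E_0^\omega[u\cdot X_n]-E_0[u\cdot X_n]$, which is a local function. For walks that cannot step backwards, its fluctuations were studied in [3, 12].

**Proposition 2.6.** *As $n\to\infty$,*
$$\frac{\mathbb EH_n^2}{\sqrt n}\to\beta^2\sqrt{\frac{v_1}\pi},\qquad \frac{\langle H_n,H_n\rangle}{n^2}\to\sigma\beta^2v_1^2,\qquad \frac{\lambda\,m(H_n)}n\to\sigma\beta^2v_1. \tag{2.15}$$

**Proposition 2.7.** *We have $\beta=0$ if and only if $u\cdot d(0)$ is almost surely constant.*

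These are proved in Appendices B and C. They give the assertions about $Q$ in Theorem 1.3, together with the identity
$$\frac{v_1\beta^4}{24}=\frac\pi{24}Q(u)^2. \tag{2.16}$$

## 3. The proof of the main result

Throughout this section $T\ge3$ is an integer, which is fixed before $N\to\infty$.

### 3.1. Step 1: From the environment to white noise

For a centered local $F$ with $\langle F,F\rangle=1$, set
$$W_N(\varphi)=\sigma^{-1/2}N^{-3/4}\sum_x\varphi(\hat x)\,F\circ\tau_x,\qquad \beta_F=\sigma^{-1/2}\lambda\,m(F).$$
The summands are bounded and have finite range of dependence. So $W_N$ converges to $W$ in finite-dimensional distributions, with all moments. If $\beta>0$, then (2.15) shows that
$$\beta_F\to\beta\quad\text{for } F=H_n/\langle H_n,H_n\rangle^{1/2},\ n\to\infty. \tag{3.1}$$

A *simple functional* $\Phi$ is a finite linear combination of products $\prod_iW(\varphi_i)$, the empty product included. In each product, the $\varphi_i\in C_c^\infty((0,T)\times\mathbb R)$ have disjoint time supports, each lying strictly between two consecutive integers. Simple functionals are dense in the $L^2$ space of the noise on $[0,T]$. We write $\Phi_N$ for the same expression with $W_N$ in place of $W$.

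We use two initial conditions:

- *point:* $\mu_N=\mu=\delta_0$ and $A=A_0$;
- *spread:* $\mu_N(x)\propto e^{-|\hat x_2|}$ on level $0$, $\mu(dx)=\frac12e^{-|x|}dx$ and $A=1$.

The noise $W$ is taken independent of $\omega$.

**Proposition 3.1.** *We have $\mathbb EG_{TN}(\mu')^2\le C_T$ for every probability measure $\mu'$ on level $0$. In each of the two cases above, and for every $\varepsilon>0$, there are a simple $\Phi$ and local functions $F,\Psi$ such that*
$$\|A\mathcal Z_T(\mu)-\Psi\Phi\|_2\le\varepsilon,\qquad \limsup_N\|G_{TN}(\mu_N)-\lambda\Psi\Phi_N\|_2\le2\varepsilon .$$
*In the spread case $\Psi=1$. In particular, $G_{TN}(\mu_N)$ converges in law to $\lambda A\mathcal Z_T(\mu)$.*

*Proof.* We first compute the second moment. Put $h_\theta(y)=h(y)f_\theta(y)f_\theta(-y)$, which is bounded above and away from zero. Splitting a pair of bridges at its common cuts and using (2.8), we get
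$$\mathbb E[G_n(\delta_0)G_n(\delta_{ye_2})]=\sum_k\mathbf E_y^\theta\Big[\frac{h_\theta(y)}{h_\theta(Y_k)}\exp\Big(\sum_{i<k}V_\theta(Y_i)\Big);\,J_k=n\Big].$$
The uniform bound follows from (2.11) and (2.12). These also give uniform integrability of the exponential.

Take $n=TN$, fix $r$, and stop the chain at its first common cut $J\ge n-r$. The overshoot $J-(n-r)$ has exponential tails, uniformly in $N$ and $r$. By Lemma 2.4, the exponent converges in law to $\beta^2\mathcal L_T$, and the distance between the walks at level $J$ tends to infinity in probability.

By (2.9), the conditional probability that $n$ is a common cut is then $\bar P(n-J\text{ is a cut})^2+o(1)$, and the final factor $h_\theta(Y_k)$ tends to one. Letting $r\to\infty$ and using the renewal theorem, we obtain
$$\mathbb EG_{TN}(\mu_N)^2\to\lambda^2\,\mathbb E[A^2]\,E\mathcal Z_T(\mu)^2. \tag{3.2}$$

Next we compute mixed moments. Let $\Psi$ be local, with $\Psi=1$ in the spread case. For large $N$ the variables $\Psi,W_N(\varphi_1),\dots,W_N(\varphi_k)$ depend on disjoint sets of sites, all below level $TN$. Since $\mathbb E^\gamma$ is a product measure,
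$$\mathbb E\Big[G_{TN}(\mu_N)\Psi\prod_iW_N(\varphi_i)\Big]=\bar E_\theta\Big[\mathbb E^X[\Psi]\prod_i\mathbb E^X[W_N(\varphi_i)];\ TN\text{ is a cut}\Big], \tag{3.3}$$
where $X$ starts from $\mu_N$.

Let $r$ now be the range of $F$, and let $z_j$ be the endpoint of $\gamma_j$. Since $\varphi$ is Lipschitz,
$$\mathbb E^X[W_N(\varphi)]=\sigma^{-1/2}N^{-3/4}\sum_{j>r}\varphi(\hat z_{j-r-1})\,\Xi_j+O(N^{-1/4})$$
in every $L^p$. If $\Xi_j$ is centered, the sum splits into $2r+1$ martingales according to $j$ modulo $2r+1$. By Burkholder's inequality these contribute $O(N^{-1/4})$ in every $L^p$. We may therefore replace $\Xi_j$ by its mean (2.14). Donsker's theorem then gives the limit $\beta_F\int\varphi(t,B_t)\,dt$.

The factor $\mathbb E^X[\Psi]$ depends on a bounded number of pieces, and its mean tends to $\mathbb E[A\Psi]$. The event in (3.3) contributes a factor $\lambda$, by the stopping argument used for (3.2). Hence
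$$\mathbb E[G_{TN}(\mu_N)\Psi\Phi_N]\to\lambda\,\mathbb E[A\Psi]\,E[\mathcal Z_T^F(\mu)\Phi], \tag{3.4}$$
where the last expectation is given by (1.2) with $\beta_F$ in place of $\beta$. Also $\mathbb E[\Psi^2\Phi_N^2]\to\mathbb E\Psi^2\,E\Phi^2$.

Choose $\Psi$ and $\Phi$ satisfying the first inequality of the proposition. The right side of (3.4) is a polynomial in $\beta_F$. By (3.1) and (3.2), we can therefore choose $F$ so that the limit of $\|G_{TN}(\mu_N)-\lambda\Psi\Phi_N\|_2$ is within $\varepsilon$ of $\lambda\|A\mathcal Z_T(\mu)-\Psi\Phi\|_2$. This suffices, as $\lambda\le1$. If $\beta=0$, take $\Phi=1$; then $F$ is not needed. ∎

### 3.2. Step 2: The lower bound

**Lemma 3.2.** *For fixed $T$, the variables $\log G_{TN}$ are uniformly integrable.*

*Proof.* By (2.5), only the lower tail matters. Put $n=TN$, and let $\mathcal F_k$ be generated by the environment below level $k$. Let $\tilde G_n(\mu)$ be the part of $G_n(\mu)$ that comes from bridges whose pieces have at most $N^{1/4}$ steps. Then $\mathbb E\tilde G_n(\mu)\ge c$. We claim that
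$$\mathbb E[\tilde G_n(\mu)\mid\mathcal F_k]\le C\,G_k(\mu),\qquad k\le n. \tag{3.5}$$

Split a bridge into three parts: up to its first visit to level $k$, at a site $z$; from there to its first cut at a level $\ge k$; and the rest. The first parts add up to at most $G_k(\mu)$. The last part is independent of the other two and has mean total weight at most one.

The middle part $\gamma$ lies within one piece, so $w(\gamma)\le C$. It is a possible initial segment of a walk from $z$, so
$$\sum_\gamma\omega(\gamma)P^\omega_{\mathrm{end}(\gamma)}(\mathcal D)\le1 .$$
The last factor is independent of $\omega(\gamma)$ and $\mathcal F_k$, and it has mean $q$. Thus $\sum_\gamma\mathbb E[\omega(\gamma)\mid\mathcal F_k]\le1/q$, which proves (3.5).

Let $\iota$ be the first $k$ with $G_k(\mu)<\delta$. By (3.5) and Proposition 3.1,
$$c\le\mathbb E\tilde G_n(\mu)\le C\delta+C_T\,\mathbb P(\iota>n)^{1/2}.$$
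So for a small fixed $\delta$ we have $\mathbb P(\iota>n)\ge c_T>0$, uniformly in $\mu$.

Appending a step $e_1$ shows that $G_\iota(\mu)\ge\kappa\delta/2$. Moreover,
$$G_{k+j}(\mu)\ge G_k(\mu)\cdot G_j(\mu')\circ\tau_{ke_1}, \tag{3.6}$$
where $\mu'$ is the normalized endpoint distribution at level $k$, which is $\mathcal F_k$-measurable. We can therefore restart at level $\iota$ in a fresh environment. Iterating gives $\mathbb P\big(G_n<(\kappa\delta/2)^j\big)\le(1-c_T)^j$. ∎

**Proposition 3.3.** *If $a>\beta^4/24$, then for large $N$,*
$$\limsup_n\frac1n\mathbb E\log G_n>-\frac aN .$$

*Proof.* By (3.6) and Jensen's inequality for $\mu'$, the sequence $\mathbb E\log G_n$ is superadditive. So it suffices to find $T$ with $\mathbb E\log G_{TN}>-aT$ for large $N$. By Proposition 3.1 and Lemma 3.2,
$$\lim_N\mathbb E\log G_{TN}=\mathbb E\log(\lambda A_0)+E\log\mathcal Z_T(\delta_0),$$
and both terms are finite. The first does not depend on $T$. By Jensen's inequality for the heat kernel, the second is at least $E\log\big(\sqrt{2\pi T}\,Z(0,0;T,0)\big)$. Theorem 1.2 completes the proof. ∎

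### 3.3. Step 3: Coarse graining and the upper bound

**Proposition 3.4.** *If $0<a<\beta^4/24$, there is $s\in(0,1)$ such that, for large $N$,*
$$\sum_y\mathbb E\big[(e^{ay_1/N}G(0,y))^s\big]<\infty. \tag{3.7}$$

*Proof.* Choose $s$ and $a'$ with $a<a'<\beta^4(1-s^2)/24$. Put $n=TN$. Constants may depend on $s$, but they depend on $T$ only where indicated. Call a piece *long* if it spans more than $N/4$ levels. Let $G^\circ$ be the part of $G$ that comes from bridges without long pieces.

*The blocks.* Let $\mathcal B_i$ be generated by the environment at the levels in $[in+N,(i+1)n)$. We will average over all other levels. Let $E_i$ be the set of sites with level in $[in,in+N/4]$. Divide it into *cells* according to the value of $\lfloor\hat z_2\rfloor$.

For $z\in E_i$ and $z'\in E_{i+1}$, consider the bridges from $z$ to $z'$ with no long piece and no cut in $[(i+1)n,z_1')$. Let $K_i(z,z')$ be the conditional mean of their total weight given $\mathcal B_i$. Set
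$$U_i(j,j')=\max_{z\text{ in cell }j\text{ of }E_i}\ \sum_{z'\text{ in cell }j'\text{ of }E_{i+1}}K_i(z,z').$$

Given $y$, let $k=\max(\lfloor y_1/n\rfloor-1,0)$. Split a bridge from $z_0=0$ to $y$ at its first cut points $z_i$ of level at least $in$, for $i\le k$. The resulting parts span disjoint sets of levels, so
$$\mathbb E[G^\circ(0,y)\mid\mathcal B_0,\dots,\mathcal B_{k-1}]\le\sum_{z_1,\dots,z_k}\prod_{i<k}K_i(z_i,z_{i+1})\;g(z_k,y).$$
Group the $z_i$ into cells and bound $g$ by (2.6). Now use Jensen's inequality, the subadditivity of $x\mapsto x^s$, and the independence of the arrays $U_i$. Summing over the sites $y$ of a given level, we get
$$\sum_{y_2}\mathbb E\,G^\circ(0,y)^s\le C_T\sqrt N\,\Big(\sup_{i,j}\sum_{j'}\mathbb E\,U_i(j,j')^s\Big)^k. \tag{3.8}$$

*Removing the maximum.* Fix $i$ and $j$. Let $\mu'$ be a translate of the spread measure $\mu_N$ to level $in$, chosen so that $\mu'(x)\asymp N^{-1/2}e^{-|\hat x_2-j|}$.

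A bridge counted in $K_i(z,z')$ has a last cut point $o$ of level at most $in+N$. Its level is at least $in+3N/4$. Thus
$$K_i(z,z')\le\sum_og(z,o)R(o,z'),$$
where $R(o,z')$ is the conditional mean weight of the admissible remaining parts. It does not depend on $z$. For $z$ in cell $j$,
$$g(z,o)\le CN^{-1/2}e^{-|\hat o_2-j|}\le C\sum_x\mu'(x)g(x,o).$$
The first inequality is (2.6). For the second, the sum of $g(x,o)$ over level $in$ is at least $c$ by (2.5). By (2.6), half of that sum comes from $|\hat x_2-\hat o_2|\le C$. Consequently $U_i(j,j')\le CU'(j')$, where
$$U'(j')=\sum_{x,o}\ \sum_{z'\text{ in cell }j'}\mu'(x)g(x,o)R(o,z').$$

We bound $U'$ in two ways. Its mean is at most the probability that a $\bar P_\theta$-path started from $\mu'$ has its first cut point of level $\ge(i+1)n$ in cell $j'$ of $E_{i+1}$. The change of measure (2.7), with $\varepsilon=\pm\frac12$, gives
$$\mathbb EU'(j')\le Ce^{CT-|j-j'|/2}. \tag{3.9}$$
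Next, extend each path by a bridge from $z'$ to level $(i+1)n+N$. By (2.5) these extensions have mean total weight at least $c$. The points $o$ and $z'$ can be recovered from the extended path. Hence $\sum_{j'}U'(j')$ is at most $C$ times a translate of
$$\mathcal Y_N:=\mathbb E[G_{(T+1)N}(\mu_N)\mid\mathcal B_0]. \tag{3.10}$$

*The continuum estimate.* Apply Proposition 3.1 with horizon $T+1$. Conditioning $\Phi_N$ on $\mathcal B_0$ deletes the products that have a factor supported outside the time interval $(1,T)$. Conditioning $\Phi$ on the noise in $[1,T]$ does the same. Conditional expectation is a contraction in $L^2$, so
$$\mathbb E\mathcal Y_N^s\to\lambda^sE\mathcal Y^s,\qquad \mathcal Y=\iint\mu_1(x)Z(1,x;T,y)\,dx\,dy .$$
Here $\mu_1(x)\le Ce^{-|x|}$ is the density of $\mu$ convolved with the heat kernel at time one.

Let $M_{j,j'}$ be the integral of $Z(1,x;T,y)$ over $[j,j+1]\times[j',j'+1]$. By Chapman–Kolmogorov, $Z(0,j;T+1,j')$ is at least $M_{j,j'}$ times a weighted average of $Z(0,j;1,x)Z(T,y;T+1,j')$ over this square. The weights depend only on the noise in $[1,T]$. Concavity of $x^s$ and independence therefore give
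$$EM_{j,j'}^s\le C\,EZ(0,j;T+1,j')^s=Ce^{-s(j-j')^2/2(T+1)}\,EZ(0,0;T+1,0)^s .$$
Summing over $j$ and $j'$, we get $E\mathcal Y^s\le C\sqrt T\,EZ(0,0;T+1,0)^s$.

Use (3.10) when $|j-j'|\le T^2$ and (3.9) otherwise. This yields
$$\limsup_N\ \sup_{i,j}\sum_{j'}\mathbb EU_i(j,j')^s\le CT^{5/2}EZ(0,0;T+1,0)^s+Ce^{s(CT-T^2/2)}.$$
By Theorem 1.2, we can fix $T$ so that the right side is less than $e^{-sa'T}$. Then (3.8) gives
$$\sum_y\mathbb E\big[(e^{ay_1/N}G^\circ(0,y))^s\big]\le C_TN^{3/2}.$$

*Long pieces.* By the exponential tails, the corresponding sum for a single long piece is at most $Ce^{-cN}$. Split a general bridge at its long pieces. The parts span disjoint levels, so the sum in (3.7) is at most
$$\sum_{j\ge0}(C_TN^{3/2})^{j+1}(Ce^{-cN})^j .$$
This is finite for large $N$. ∎

### 3.4. Step 4: Back to the rate functions

By compactness, it suffices to prove (1.3) along sequences $\theta'\to0$ with $\theta'/|\theta'|\to u$. Fix $a>0$, and put
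$$N=\lfloor|\theta'|^{-4}\rfloor,\qquad \theta=\theta'-\frac aNe_1 .$$
Then (2.1) holds, and
$$\Lambda_a(\theta')-\Lambda_a(\theta)=\frac{av_1+o(1)}N. \tag{3.11}$$
Consider the series
$$\mathcal S=\sum_ne^{-n\Lambda_a(\theta)}E_0^\omega e^{\theta'\cdot X_n},$$
in which a path $\gamma$ has weight $\omega(\gamma)w(\gamma)e^{a\Delta_1(\gamma)/N}$.

Suppose that $a>\beta^4/24$. If $\Lambda_q(\theta')<\Lambda_a(\theta)$, then $\mathcal S<\infty$ almost surely. Since $e^{an/N}G_n\le\mathcal S$ and $\mathbb EG_n\le1$, Fatou's lemma gives $\limsup_nn^{-1}\mathbb E\log G_n\le-a/N$. This contradicts Proposition 3.3. Hence $\Lambda_q(\theta')\ge\Lambda_a(\theta)$ for large $N$.

Suppose that $a<\beta^4/24$. Split the trajectory at its first cut point $x$ and at the last cut point $y$ reached by time $n$. This gives
$$\mathcal S=\mathcal S_0+\sum_{x,y}\mathcal S_1(x)\,e^{a(y_1-x_1)/N}G(x,y)\,\mathcal S_2(y),$$
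where $\mathcal S_0$ collects the times before the first cut. The factor $\mathcal S_1(x)$ depends only on levels below $x_1$, and $\mathcal S_2(y)$ only on levels $\ge y_1$.

By the exponential tails, $\mathcal S_0$ and $\mathcal S_2(y)$ have bounded means, and $\mathbb E\mathcal S_1(x)\le Ce^{-c|x|}$. Proposition 3.4 now gives $\mathbb E\mathcal S^s<\infty$. Hence $\Lambda_q(\theta')\le\Lambda_a(\theta)$ for large $N$.

Combine these bounds with (3.11), using $\Lambda_q\le\Lambda_a$ when $\beta=0$. We obtain
$$N\big(\Lambda_a(\theta')-\Lambda_q(\theta')\big)\to\frac{v_1\beta^4}{24}.$$
By (2.16), this is (1.3).

Finally, write $\xi=\nabla\Lambda_a(\theta)$, so that $\theta=\Sigma^{-1}(\xi-v)+O(|\xi-v|^2)$. Put $D=\Lambda_a-\Lambda_q$. The concave function $\theta'\mapsto\theta'\cdot\xi-\Lambda_q(\theta')$ equals $I_a(\xi)+D(\theta)$ at $\theta$. Near $\theta$ it is at most
$$I_a(\xi)-c|\theta'-\theta|^2+D(\theta').$$
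On the circle $|\theta'-\theta|=|\theta|^{3/2}$ this is smaller than $I_a(\xi)$, so the maximum is attained inside the circle. There $D(\theta')=D(\theta)+o(|\theta|^4)$ by (1.3). This proves (1.4) and completes the proof of Theorem 1.3. ∎

## Appendix A: Proof of Lemma 2.4

### A.1. A Lyapunov function

Fix a small $\delta>0$. Let $\psi$ be the even convex function on $\mathbb Z$ with $\psi(0)=0$ and second differences
$$\psi''(y)=e^{-\delta|y|}\quad(|y|>K),\qquad \psi''(y)=e^{-\delta K}\varepsilon^{K+1-|y|}\quad(|y|\le K),$$
where $\varepsilon\le1/2$. Its Lipschitz constant is at most $C/\delta$. Put $a_\theta(y)=\mathbf E_y^\theta\psi(Y_1)-\psi(y)$. We claim that for large $K$ and small $\varepsilon$, uniformly in small $\theta$,
$$c_\delta e^{-\delta|y|}\le a_\theta(y)\le C_\delta e^{-\delta|y|}. \tag{A.1}$$

For independent paths, the step of $Y$ is symmetric and has exponential tails. It equals $1$ with probability at least $c$. So the mean increase of $\psi$ lies between $c\psi''(y)$ and $C_\delta e^{-\delta|y|}$. By (2.9), passing to $\mathbf P_y^\theta$ changes it by at most $C\delta^{-1}e^{-c|y|}$. This proves the upper bound, and also the lower bound for $|y|>K$.

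For $|y|\le K$ we have $\psi(|y|+1)\ge\psi''(y)/2$ and $\psi(y)\le C\varepsilon\psi''(y)$. By ellipticity, $|Y|$ increases by one with probability at least $c$. Since $\psi\ge0$, the lower bound follows for small $\varepsilon$.

Multiply $\psi$ by a constant so that $\psi(y)=|y|+O(1)$. Write
$$\psi(Y_k)=\psi(Y_0)+M_k+\mathcal A_k,\qquad \mathcal A_k=\sum_{i<k}a_\theta(Y_i),$$
where $M$ is a martingale. The function $\psi a_\theta$ is bounded, so the mean of $(\psi(Y_k)-\psi(Y_0))_+^2$ grows by at most $C_\delta$ per step. Hence $\mathbf E_y^\theta\mathcal A_n\le C_\delta\sqrt n$. As $\delta$ is arbitrary, every localized $\phi$ satisfies
$$\sup_y\mathbf E_y^\theta\sum_{k<n}|\phi(Y_k)|\le C_\phi\sqrt n. \tag{A.2}$$
Khas'minskii's lemma, applied on a bounded number of subintervals of $[0,n]$, gives (2.12).

### A.2. The scaling limit

By (A.2), the chain spends $O(\sqrt N)$ of its first $O(N)$ steps in any bounded set. As $|y|\to\infty$ and $\theta\to0$, the mean increment of $J$ tends to $\mathbf E_\infty J_1$. The variance of the increment of $M$ tends to $2\sigma^2\mathbf E_\infty J_1$. By the martingale invariance principle, $M_{k(t)}/(\sigma\sqrt N)$ converges to a Brownian motion of variance $2t$.

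The process $\mathcal A$ is increasing. Its total growth while $|Y|>N^{1/4}$ is $o(1)$. Since $\psi\ge0$, it follows that
$$\mathcal A_k=\max_{i\le k}\big(\psi(Y_0)+M_i\big)_-+O(N^{1/4}),\qquad k\le CN.$$
Skorokhod's lemma and Tanaka's formula now give
$$\frac1{\sigma\sqrt N}\big(|Y_{k(t)}|,\mathcal A_{k(t)}\big)\to\big(|B_t-B'_t|,\,2\mathcal L_t\big). \tag{A.3}$$

It remains to replace $a_\theta$ by $\phi$. Let $\nu_N(z)=N^{-1/2}\#\{k<k(t):Y_k=z\}$. By (A.2), these random measures are tight in $\ell^1(e^{-\delta|z|})$ for every $\delta>0$. The difference
$$\nu_N(z)-\sum_y\nu_N(y)\mathbf P_y^\theta(Y_1=z)$$
is $N^{-1/2}$ times the sum of a bounded term and a martingale of variance $O(\sqrt N)$. So every limit point of $\nu_N$ is invariant for the chain with $\theta=0$.

That chain is irreducible. It is recurrent because, by (2.9), $\sqrt{|y|}$ is superharmonic outside a finite set. Its invariant measures are therefore the multiples of a single measure $\nu$. When $Y_0=0$ the limit points are nonzero by (A.3), so $\nu$ integrates localized functions.

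Normalize $\nu$ by $\nu(a_0)=2\sigma$. Then $\nu_N(\phi)-\nu(\phi)\nu_N(a_\theta)/2\sigma\to0$ in probability. For $\phi\ge0$, monotonicity makes the convergence locally uniform in $t$. Together with (A.3), this proves the lemma. ∎

## Appendix B: Proof of Proposition 2.6

Here $\theta=0$, and the coordinates $\hat x$ are defined with $n$ in place of $N$.

### B.1. Smoothed sums

For constants $0\le t_1<t_2$, let
$$\rho(t)=\min\big(1,\ n^{-1/3}\operatorname{dist}(t,[t_1n,t_2n]^c)\big),\qquad \Gamma=\sum_{i\ge1}\rho(T_i)S(\gamma_i).$$
The *clock* $T_i$ is either the time at which $\gamma_i$ starts or the number $(i-1)\bar E|\gamma_1|$. In both cases $\Gamma$ is a martingale sum, with mean zero and $\|\Gamma\|_2\le C\sqrt n$. We call the two intervals where $\rho$ is not locally constant the *ramps*.

Let $\Gamma'$ be the sum of this kind with the time clock and $[t_1,t_2]=[0,1]$, and let $\rho'$ be its weight. It differs from $u\cdot(X_n-nv)$ by the initial segment, an overshoot, and a martingale sum with $O(n^{1/3})$ terms. Hence
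$$\|H_n-E_0^\omega\Gamma'\|_2\le Cn^{1/6}. \tag{B.1}$$

Evaluate $\Gamma$ on a walk from $0$, and $\Gamma'$ on a second walk from $x$ in the same environment. Let $J_0<J_1<\cdots$ be their common cuts. After $J_0$ the pair has conditional law $\mathbf P_{Y_0}$. Let $\rho_k,\rho_k'$ be the weights of the pieces that start at level $J_k$.

**Lemma B.1.** *Uniformly in $x$,*
$$\operatorname{Cov}(E_0^\omega\Gamma,E_x^\omega\Gamma')=E\sum_k\rho_k\rho_k'\,b(Y_k)+O(n^{1/3}). \tag{B.2}$$
*The same holds with a second copy of $\Gamma$ in place of $\Gamma'$.*

*Proof.* The covariance equals $E[\Gamma\Gamma']$. Let $\zeta_k$ be the variable (2.10) for the pair between $J_k$ and $J_{k+1}$. Summation by parts gives
$$\Gamma=\Gamma_*+\sum_k\rho_k\zeta_k+\sum_kD_k .$$
Here $\Gamma_*$ is the part of $\Gamma$ below $J_0$ plus $\rho_0\eta(Y_0)$, and
$$D_k=\sum_{\gamma_i\text{ between }J_k\text{ and }J_{k+1}}(\rho(T_i)-\rho_k)S(\gamma_i)+(\rho_{k+1}-\rho_k)\eta(Y_{k+1}).$$

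The variable $|D_k|$ is at most $Cn^{-1/3}$ times the squared length of the corresponding bridge. It vanishes unless the clock meets a ramp during that bridge. Under $\mathbf P_\infty$, the sum in $D_k$ is centered, by Wald's identity applied conditionally on the second walk.

Let $d_k$ be the distance from the clock at $J_k$ to the ramps. Write $E_k$ for expectation given both paths up to $J_k$. Then (2.9) gives
$$E_kD_k^2\le Cn^{-2/3}e^{-cd_k},\qquad |E_kD_k|\le Cn^{-1/3}e^{-cd_k-c|Y_k|}.$$
The clock advances by at least one per step, so $\sum_ke^{-cd_k}\le Cn^{1/3}$. Applying (2.12) on successive clock intervals of length $n^{1/3}$, we also get $\|\sum_ke^{-cd_k-c|Y_k|}\|_2\le Cn^{1/6}$. Therefore $\|\sum_kD_k\|_2\le Cn^{-1/6}$. Dropping this term, for either walk, changes $E[\Gamma\Gamma']$ by $O(n^{1/3})$.

By Doob's inequality, $\Gamma_*$ and $\Gamma_*'$ have norm $O(\sqrt n)$. For the walk that starts at the higher level the norm is $O(n^{-1/3})$, by Lemma 2.1 and the bound $\rho(t)\le tn^{-1/3}$. So $E[\Gamma_*\Gamma_*']=O(n^{1/6})$. Both variables are orthogonal to the martingales $\sum_k\rho_k\zeta_k$ and $\sum_k\rho_k'\zeta_k'$. The covariance of these martingales is the main term of (B.2). ∎

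### B.2. Passing to the limit

Suppose that $\hat x\to(t,y)$. By the law of large numbers, each clock equals the number of levels crossed divided by $v_1$, up to $o(n)$. By Lemma 2.1 and the central limit theorem for a single walk, $Y_0/(\sigma\sqrt n)$ converges in law.

Lemma 2.4 then shows that the main term of (B.2), divided by $\sqrt n$, converges to
$$\beta^2\,E\,\mathcal L\big([v_1t_1,v_1t_2]\cap[t,t+v_1]\big). \tag{B.3}$$
Here $\mathcal L$ is the collision local time of Brownian motions started from the space-time points $(0,0)$ and $(t,y)$. For $x=0$ and $[t_1,t_2]=[0,1]$, the limit is $\beta^2\sqrt{v_1/\pi}$. With (B.1), this proves the first limit in (2.15).

Lemma B.1 and (2.12) also give $\|E_0^\omega\Gamma\|_2\le Cn^{1/4}$. So we may replace $E^\omega\Gamma'$ by $H_n$ in (B.2), at a cost of $O(n^{5/12})$.

We now sum over $x$. Let $\mathcal R=\{|\hat x_1|\le C,\ |\hat x_2|\le n^{1/20}\}$, with $C$ large. By (2.2), for $r\ge Cn$ the sum $\Gamma$ can be computed from the first $r$ steps, except with probability $Ce^{-cr}$. By moderate deviations for the pieces, a walk of $O(n)$ steps stays in $\frac13\mathcal R$, except with probability $Ce^{-cn^{1/10}}$. By independence of the environment, the covariances with $x\notin\mathcal R$ therefore add up to $o(1)$.

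Inside $\mathcal R$ the errors add up to $O(n^{3/2+1/20+5/12})=o(n^2)$. By Kolmogorov's inequality, the probability that $|Y_k|\le\sqrt n$ for some $k$ with $\rho_k\rho_k'\ne0$ is at most $C/(1+\hat x_2^2)$. By (A.2) and the Markov property, the main term is therefore at most $C\sqrt n/(1+\hat x_2^2)$ in absolute value. So dominated convergence applies.

There are $\sigma n^{3/2}$ sites per unit area in the coordinates $\hat x$. Integrating the mean local time of an interval over $y$ gives the length of the interval. Integrating (B.3) over both $y$ and $t$, we obtain
$$\sum_x\operatorname{Cov}(E_0^\omega\Gamma,H_n\circ\tau_x)=\big(\sigma\beta^2v_1^2(t_2-t_1)+o(1)\big)n^2. \tag{B.4}$$
The same computation, with both sums replaced by $H_n$, gives the second limit in (2.15).

For the third limit, use the deterministic clock with $t_1=3\bar E|\gamma_1|$ and $t_2=t_1+1$. Then $\Gamma$ involves only indices $i>2n$. By (2.14), the left side of (B.4) equals $m(H_n)\sum_i\rho(T_i)$. Since $\sum_i\rho(T_i)\sim n/\bar E|\gamma_1|=\lambda v_1n$, the limit follows. ∎

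## Appendix C: Proof of Proposition 2.7

If $u\cdot d(0)$ is constant, then $H_n=0$ and so $\beta=0$. Suppose that it is not constant. Call a site $x$ *good* if $u\cdot(d(x)-v)\ge\delta$. After replacing $u$ by $-u$ if necessary, we can choose $\delta>0$ so that good sites have positive probability.

Put $S_n=u\cdot(X_n-nv)$. We will find a local event $\mathcal E$ whose translates $\mathcal E_x$ satisfy
$$\sum_x\big(E_0[S_n\mid\mathcal E_x]-E_0S_n\big)\ge cn\qquad\text{for large }n. \tag{C.1}$$
This says that $\langle H_n,\mathbf 1_{\mathcal E}\rangle\ge cn$. Cauchy–Schwarz and the second limit in (2.15) then give $\beta>0$.

Changing $\delta_0$, we may take $\ell\in\mathbb Z^2$ with coprime coordinates. Call $x\cdot\ell$ the *altitude* of $x$. In every environment satisfying (1.1), the altitude of the walk has bounded steps and drift at least $\delta_0$.

We need one preliminary bound. Suppose that the environment is arbitrary below altitude $k$, subject to (1.1), and has its original law from altitude $k$ upwards. If the walk starts at altitude at least $k-K$, with $K\ge0$, then
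$$\sup_n|E[S_n-S_0]|\le C(1+K). \tag{C.2}$$
Indeed, define cuts with altitudes in place of levels. The argument of Lemma 2.1 shows that the first cut above $k$ is reached in mean time at most $C(1+K)$. From then on the walk consists of i.i.d. pieces with exponential tails, on which $S$ is centered. Wald's identity gives (C.2).

Let $\mathcal E$ be the event that all sites $y$ with $0\le y\cdot\ell<R$ and $|y\cdot\ell^\perp|\le R'$ are good. Take $x$ of altitude $k>0$, and let $t_k$ be the first time the altitude of the walk is at least $k$. Conditioning on $\mathcal E_x$ does not affect the walk up to $t_k$.

On $\{t_k<n\}$, consider the mean of $S_n-S_{t_k}$ given the path up to $t_k$. Denote it by $e^0$ without further conditioning, and by $e^x$ when $\mathcal E_x$ is imposed. Denote it by $e^\infty$ when all sites of the strip $\{k\le y\cdot\ell<k+R\}$ are conditioned to be good. By (C.2), $|e^0|\le C$.

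The process $S_n-\sum_{t<n}u\cdot(d(X_t)-v)$ is a martingale. Crossing the strip takes at least $cR$ steps, and the mean time spent below it after $t_k$ is bounded. Once the strip is crossed, (C.2) applies. Hence
$$e^\infty\ge\delta\min(cR,\,n-t_k)-C. \tag{C.3}$$

Say that the walk *enters inside* if $|(X_{t_k}-x)\cdot\ell^\perp|\le R'$. Let $D_x$ be the distance from $X_{t_k}$ to the nearer of the two lines $(y-x)\cdot\ell^\perp=\pm R'$. Couple the environment of $e^x$ with that of $e^\infty$ if the walk enters inside, and with that of $e^0$ otherwise.

The two walks agree until they visit the strip on the other side of one of these lines. This takes at least $cD_x$ steps. The time from $t_k$ to the last visit to the strip has exponential tails, with constants that do not depend on $R'$. If the walks separate $t$ steps after $t_k$, then (C.2) applies to both with $K=C(R+t)$. Thus $e^x$ differs from $e^\infty$, or from $e^0$ respectively, by at most $C_Re^{-cD_x}$.

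Among the sites $x$ of altitude $k$, the walk enters inside for a number of them between $cR'$ and $CR'$. The errors add up to at most $C_R$. By (C.3), we can choose $R$ and then $R'$ so that
$$\sum_{x\cdot\ell=k}(e^x-e^0)\ge1\qquad\text{on }\{t_k\le n-R\}.$$
The mean number of such altitudes $k$ is at least $\delta_0(n-R)$. At most $CR$ altitudes have $n-R<t_k<n$, and each contributes at least $-C_{R,R'}$. For sites $x$ of altitude at most $0$, the same coupling from time $0$ bounds the term in (C.1) by $C_{R,R'}e^{-c|x|}$. This proves (C.1). ∎
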